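\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{examples}[lemma]{Examples}
\newtheorem{notation}[lemma]{Notation}
\newcommand{\ep}{\varepsilon}
\newcommand{\Path}{{\rm Path}}

\begin{document}

\title[Isomorphisms of Leavitt path algebras]{Isomorphisms of Leavitt path algebras. The inverse and the sign of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary isomorphisms between Leavitt path algebras of finite graphs in which every vertex connects to an extreme cycle. The field is arbitrary, and no grading, involution or diagonal is assumed to be preserved. We prove that every isomorphism preserves the path algebra up to a bounded number of ghost edges. This has three consequences. First, the length of the inverse of an isomorphism is bounded explicitly, so it is decidable whether a homomorphism is invertible. Second, two such algebras are Morita equivalent if and only if their path algebras are linked by a Morita context whose trace ideals lie between the arrow ideals and their powers. Third, a Morita equivalence which changes $\det(1-N_E)$ produces a finite-dimensional algebra of finite global dimension with Cartan determinant $-1$. Hence the Cartan determinant conjecture implies a negative answer to the algebraic Kirchberg--Phillips question, and a complete classification of the purely infinite simple Leavitt path algebras of finite graphs.
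\end{abstract}
\maketitle

\section{Introduction and preliminary results}

How much of a finite graph $E$ can be read from the algebra $L_K(E)$? In their computation of the center, Corrales Garc\'{\i}a, Mart\'{\i}n Barquero, Mart\'{\i}n Gonz\'alez, Siles Molina and Solanilla Hern\'andez \cite{CMMSS} isolate a dense ideal with three summands. Those coming from line points and from cycles without exits are sums of matrix rings. The third comes from the extreme cycles and is a sum of purely infinite simple algebras.

For these last algebras the question is open. Let $N_E$ be the adjacency matrix. The group $K_0$, the class of the unit and $\det(1-N_E)$ determine the algebra \cite{ALPS}. The \emph{algebraic Kirchberg--Phillips question} asks whether the determinant can be dropped (see \cite{CH}). Its test case is whether the Leavitt algebra $L_2$, of determinant $-1$, is isomorphic to its Cuntz splice $L_{2-}$, of determinant $1$.

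The difficulty is that little is known about a general isomorphism. The available rigidity theorems assume that some structure is preserved: the diagonal (\cite{MM}, see \cite{CH} for the algebraic version), the involution over $\mathbb Z$ \cite{JS}, or the grading \cite{BD}. Yet there are many automorphisms of other kinds, such as those of Kuroda and Nam \cite{KN}.

In this paper we show that one piece of structure is always preserved. Suppose that every vertex of the finite graphs $E$ and $F$ connects to an extreme cycle, and let $I_F$ be the ideal of the path algebra $KF$ generated by the edges. Then every isomorphism $\varphi\colon L_K(E)\to L_K(F)$ satisfies
$$\varphi(KE)\,I_F^m\subseteq KF$$
for an explicit $m$ (Theorem \ref{rigidity}). In other words, the image of a path of any length can be written with at most $m$ ghost edges in each monomial. This is a linear counterpart of the description of the automorphisms of the Higman--Thompson groups by finite transducers \cite{BCMNO}. It turns Morita equivalence into a relation between path algebras (Corollary \ref{morita}).

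In Section \ref{inverse} we bound the length of $\varphi^{-1}$ in terms of the length of $\varphi$ (Theorem \ref{bound}), in analogy with Gabber's bound for polynomial automorphisms \cite{BCW}. This gives equations for the automorphism group of a Leavitt algebra, and an algorithm which decides whether a given endomorphism is an automorphism. The closest result we know is the criterion of Conti and Szyma\'nski \cite{CS}, which concerns graded $*$-endomorphisms of Cuntz algebras.

In Section \ref{determinant} we attach to a Morita equivalence a finite-dimensional algebra $D$ of finite global dimension, whose Cartan matrix $C_D$ satisfies
$$\det(1-N_F)=\det C_D\cdot\det(1-N_E).$$
The \emph{Cartan determinant conjecture} asserts that $\det C_D=1$ for every finite-dimensional algebra of finite global dimension. It holds in global dimension two \cite{Z}, for positively graded algebras with semisimple zero component \cite{W} and for representation-finite algebras \cite{En,CG}; see \cite{LSZ} for a recent discussion. We do not prove this conjecture, so we do not settle the Kirchberg--Phillips question unconditionally. Corollary \ref{classification} assumes the conjecture; all the other results are unconditional.

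\medskip

We now fix the notation. All graphs are finite, $K$ is any field, and modules are right modules unless we say otherwise. Homomorphisms are unital and $K$-linear, and Morita equivalences are $K$-linear.

A graph $E$ has vertices $E^0$, edges $E^1$ and source and range maps $s,r$. We write $E^n$ for the set of paths of length $n$, $|\alpha|$ for the length of $\alpha\in\Path(E)$, and
$$\pi_E(n):=\hbox{the number of paths of length less than } n.$$
The algebra $L_K(E)$ is generated by the vertices, which are orthogonal idempotents with sum $1$, and by elements $e,e^*$ for $e\in E^1$, subject to
$$e=s(e)\,e\,r(e),\qquad e^*=r(e)\,e^*s(e),\qquad e^*f=\delta_{e,f}\,r(e),\qquad v=\sum_{s(e)=v}ee^*,$$
the last relation for every vertex $v$ which is not a sink. We refer to \cite{AAS} for its basic properties. It is $\mathbb Z$-graded, it has a $K$-linear involution $*$, and it contains the path algebra $KE$, which is left and right hereditary. By convention $I_E^n=KE$ for $n\le 0$.

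Let $L_K(E)_{\le \ell}$ be the span of the monomials $\alpha\beta^*$ with $|\alpha|,|\beta|\le\ell$. Note that
\begin{equation}\label{absorb}
L_K(E)_{\le \ell}\,I_E^{\ell+j}\subseteq I_E^j\qquad (j\ge 0).
\end{equation}
The \emph{length} of a homomorphism $\varphi\colon L_K(E)\to L_K(F)$ is the least $\ell\ge 1$ such that $\varphi$ sends all vertices, edges and ghost edges into $L_K(F)_{\le\ell}$.

An element $x$ of a $KE$-module is \emph{torsion} if $xI_E^n=0$ for some $n$. The module is \emph{torsion-free} if it has no nonzero torsion element, and \emph{locally finite} if its cyclic submodules are finite-dimensional.

For the rest of this section $E$ has no sinks, $A=KE$, $I=I_E$ and $L=L_K(E)$. Then $1=\sum_{\gamma\in E^n}\gamma\gamma^*$ for every $n$, so $L$ is the increasing union of the $A$-bimodules
$$L^{(n)}:=\{z\in L \mid zI^n\subseteq A\}=\bigoplus_{\gamma\in E^n}A\gamma^*.$$
The next two lemmas are essentially known from the work of Ara and Brustenga \cite{AB}, and the second rests on an argument of Lewin \cite{Le}. We include short proofs.

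\begin{lemma}\label{local}
\begin{enumerate}[\rm (i)]
\item $L$ is a flat left $A$-module. For every $A$-module $N$, the kernel of $N\to N\otimes_AL$ is the set of torsion elements.
\item If $U$ is a right $A$-submodule of $L$, then the multiplication $U\otimes_AL\to L$ is injective. Moreover, $UL=L$ if and only if $U$ contains a power of $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). The map $z\mapsto(z\gamma)_\gamma$ identifies $L^{(n)}$ with the projective left module $\bigoplus_{\gamma\in E^n}Ar(\gamma)$. Under this identification $N\to N\otimes_AL^{(n)}$ becomes $x\mapsto(x\gamma)_\gamma$. Pass to the limit.

(ii). An element of $U\otimes_AL$ has the form $\sum_{\gamma\in E^n}u_\gamma\otimes\gamma^*$ with $u_\gamma\in Ur(\gamma)$, and its image multiplied by $\gamma$ is $u_\gamma$. If $1=\sum u_iz_i$ with $u_i\in U$ and $z_i\in L^{(n)}$, then $I^n\subseteq U$. Conversely, $I^nL=L$.
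\end{proof}

\begin{lemma}\label{fp}
A finitely presented $L$-module $M$ is locally finite over $A$ if and only if it has no nonzero projective $L$-submodule. If $N$ is a finite-dimensional $A$-module, then $N\otimes_AL$ is such a module.
\end{lemma}
\begin{proof}
A finite-dimensional module $N$ is finitely presented, and $N\otimes_AL$ is the union of the finite-dimensional $A$-submodules $\sum_{\gamma\in E^n}N\otimes\gamma^*$.

If $0\neq z\in L$, then $0\ne z\gamma\in A$ for some path $\gamma$, and $z\gamma A\cong r(\gamma)A$ is infinite-dimensional. So no nonzero projective $L$-module is locally finite.

Conversely, write $M=L^k/\sum_i y_iL$. Replacing each $y_i$ by the elements $y_i\gamma$, $\gamma\in E^n$, we may assume $y_i\in A^k$. Then $M=(A^k/R)\otimes_AL$ for $R=\sum y_iA$. Grade $A^k$ by length, let $R_j$ be the set of elements of $R$ of degree at most $j$, and choose $c$ with $y_i\in R_c$ for all $i$.

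Write $R_c=R_{c-1}\oplus R'$, with $R'$ stable under the vertices. Since $R_{c-1}e\subseteq R_c$ for every edge $e$, we have $R=R_{c-1}+R'A$. Taking components of degree $c$ maps $R'$ bijectively onto a subspace $\Lambda$. Hence every nonzero element of $R$ of degree at least $c$ has its top component in $\Lambda A$.

If $\Lambda$ is the whole component of degree $c$, then $A^k/R$ is finite-dimensional and $M$ is locally finite. Otherwise there are a vertex $v$ and a homogeneous $y=yv$ of degree $c$ outside $\Lambda$. Then $yA\cong vA$ and $yA\cap R=0$, so $M$ contains a copy of $vL$ by flatness.
\end{proof}

\section{Extreme graphs. The image of the path algebra}\label{image}

By Lemma \ref{fp}, the class of finitely presented locally finite modules depends only on the algebra $L_K(E)$. In this section we use these modules to locate the path algebra.

Recall from \cite{CMMSS} that a cycle is \emph{extreme} if it has an exit and every path starting on it can be prolonged so as to end on it.

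\begin{definition}
A finite graph is \emph{extreme} if each of its vertices connects to an extreme cycle.
\end{definition}

Every vertex of a finite graph connects to a line point, to a cycle without exits or to an extreme cycle \cite[Section 2]{CMMSS}. So a graph is extreme exactly when it has no sinks and every cycle has an exit. This is the case whenever $L_K(E)$ is purely infinite simple.

\begin{lemma}\label{separation}
Let $E$ be an extreme graph. For every $m$ there is a right ideal $\mathfrak a\subseteq I_E^m$ of $KE$ such that $KE/\mathfrak a$ is finite-dimensional and torsion-free.
\end{lemma}
\begin{proof}
Let $W$ be the vector space with basis the infinite paths $p=e_1e_2\cdots$. It is a torsion-free $KE$-module for the action $p\cdot\alpha=q$ if $p=\alpha q$, and $p\cdot\alpha=0$ if $p$ does not start with $\alpha$.

Let $\alpha$ be a path with $|\alpha|<m$. Prolong it to a path $\alpha'$ of length at least $m$ which ends at the source $w$ of an exit $e$ of an extreme cycle $c$, and base $c$ at $w$. There is a closed path $d$ which starts with $e$ and stops at its first return to $w$. Put $p_\alpha=\alpha'cddd\cdots$. This path has finitely many tails, so it generates a finite-dimensional module.

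The first edge of $c$ does not occur in $d$. Hence none of the first $m$ tails of $p_\alpha$ is periodic, and each of them occurs only once in the sequence of tails. Therefore $p_\alpha\cdot b=0$ implies that the coefficient of $\alpha$ in $b$ is zero. Take for $\mathfrak a$ the intersection of the annihilators of the finitely many $p_\alpha$.
\end{proof}

By Lemma \ref{local} we may regard a torsion-free module $N$ as a submodule of $N\otimes_{KE}L_K(E)$.

\begin{lemma}\label{reflexive}
Let $E$ be an extreme graph and $z\in L_K(E)$. If $Nz\subseteq N$ for every finite-dimensional torsion-free $KE$-module $N$, then $z\in KE$.
\end{lemma}
\begin{proof}
Choose $n$ such that $z\gamma\in KE$ for all $\gamma\in E^n$, and $m>n$ larger than the degrees of these elements. Let $N=KE/\mathfrak a$ be as in Lemma \ref{separation}. There is $b\in KE$ with $\bar 1z=\bar b$, so $z\gamma-b\gamma\in\mathfrak a\subseteq I_E^m$ for all $\gamma\in E^n$. If $b'$ is the part of $b$ of degree less than $m-n$, we get $z\gamma=b'\gamma$ for all $\gamma\in E^n$. Hence $z=b'$.
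\end{proof}

The next result passes from finiteness on each module to a uniform bound.

\begin{proposition}\label{depth}
Let $F$ be an extreme graph, and let $A$ be the subalgebra of $L_K(F)$ generated by elements $g_1,\dots,g_k\in L_K(F)_{\le\ell}$, where $\ell\ge1$. Suppose that $N\otimes_{KF}L_K(F)$ is locally finite over $A$ for every finite-dimensional $KF$-module $N$. Then $AI_F^m\subseteq KF$ for $m=\pi_F(\ell)$.
\end{proposition}
\begin{proof}
Write $L=L_K(F)$. Let $N$ be finite-dimensional and torsion-free, and put $M=N\otimes_{KF}L$. Choose a complement $C$ of $N$ in $NL^{(1)}$ which is stable under the vertices, and a basis of $C$ whose elements $c$ satisfy $c=cv_c$ for some vertex $v_c$. Note that $CI_F\subseteq N$.

For each $j$ we have $M=\bigoplus_{\gamma\in F^j}M\gamma^*$, and right multiplication by $\gamma^*$ is injective on $Mr(\gamma)$. By induction it follows that
$$NL^{(j)}=N\oplus\bigoplus_{|\gamma|<j}C\gamma^*,$$
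and that the elements $c\gamma^*$ with $r(\gamma)=v_c$ are a basis of a complement of $N$ in $M$.

Fix $c$. For $y\in M$ let $y(\gamma)$ be the coefficient of $c\gamma^*$ in $y$, with $y(\gamma)=0$ if $r(\gamma)\neq v_c$. If $r(\alpha)=r(\beta)$ and $|\beta|\le\ell\le|\gamma|$, then
\begin{equation}\label{coef}
(y\alpha\beta^*)(\gamma)=\begin{cases} y(\alpha\gamma') & \hbox{if } \gamma=\beta\gamma',\\ 0& \hbox{if $\gamma$ does not start with $\beta$.}\end{cases}
\end{equation}
Indeed, $\alpha\beta^*$ sends a basis element $c'(\alpha\gamma')^*$ to $c'(\beta\gamma')^*$, and it sends $N$ and all the other basis elements into $N\beta^*\subseteq NL^{(\ell)}$.

Embed the free algebra $K\langle x_1,\dots,x_k\rangle$ in a division $K$-algebra $\mathcal D$, and let $\Omega=\mathcal D((t))$, a division ring with its $t$-adic valuation. In $\Omega\otimes_KL$ write
$$G:=\sum_i tx_i\otimes g_i=\sum a_{\alpha,\beta}\otimes\alpha\beta^*,$$
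where $a_{\alpha,\beta}\in t\mathcal D$, $r(\alpha)=r(\beta)$ and $|\alpha|,|\beta|\le\ell$. Let $\mathcal H$ be the left $\Omega$-vector space of the finitely supported functions $\psi\colon\Path(F)\to\Omega$ such that
\begin{equation}\label{rec}
\psi(\gamma)=\sum_{\alpha,\beta:\ \gamma=\beta\gamma'}\psi(\alpha\gamma')\,a_{\alpha,\beta}\qquad\hbox{whenever }|\gamma|\ge\ell .
\end{equation}

We claim that every $\psi\in\mathcal H$ vanishes on the paths of length at least $m$. If $\psi\ne 0$, then by (\ref{rec}) a value of least valuation can only be taken at a path of length less than $\ell$. So restriction to these paths is injective on $\mathcal H$, and $\dim_\Omega\mathcal H\le m$.

Call \emph{height} of $\psi\neq0$ the largest length of a path in its support. For an edge $f$ put $\psi_f(\gamma)=\psi(\gamma f)$ if $r(\gamma)=s(f)$, and $\psi_f(\gamma)=0$ otherwise. Then $\psi_f\in\mathcal H$, and if $\psi$ has height $h\ge1$, some $\psi_f$ has height $h-1$. So $\mathcal H$ has elements of heights $0,1,\dots,h$. They are linearly independent, hence $h<m$, which proves the claim.

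Now take $y\in N$. Since $yA$ is finite-dimensional, the series
$$\Psi=\sum_{n\ge0}\ \sum_{i_1,\dots,i_n}t^nx_{i_1}\cdots x_{i_n}\otimes yg_{i_1}\cdots g_{i_n}$$
defines an element of $\Omega\otimes_K yA$, and $\Psi=1\otimes y+\Psi G$. By (\ref{coef}) the function $\gamma\mapsto\Psi(\gamma)$ belongs to $\mathcal H$. The words in the $x_i$ are linearly independent over $K$, so the claim gives $(yg_{i_1}\cdots g_{i_n})(\gamma)=0$ for $|\gamma|\ge m$.

As $c$ and $y$ were arbitrary, $NA\subseteq NL^{(m)}$ and so $NAI_F^m\subseteq N$. Lemma \ref{reflexive} finishes the proof.
\end{proof}

\begin{theorem}\label{rigidity}{\rm\bf (Rigidity of the path algebra).}
Let $E$ and $F$ be extreme graphs and let $\varphi\colon L_K(E)\to L_K(F)$ be an isomorphism of length at most $\ell$. Then
$$\varphi(KE)\,I_F^m\subseteq KF\qquad\hbox{for } m=\pi_F(\ell).$$
\end{theorem}
\begin{proof}
Let $N$ be a finite-dimensional $KF$-module. By Lemma \ref{fp} for $F$, the module $N\otimes_{KF}L_K(F)$ is finitely presented and has no nonzero projective submodule. By Lemma \ref{fp} for $E$, it is locally finite over $\varphi(KE)$. Apply Proposition \ref{depth}.
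\end{proof}

\begin{examples}
(i). One cannot take $m=0$. For the graph with one vertex and two loops $e,f$, the assignment
$$e\mapsto e-fe^*,\qquad f\mapsto f,\qquad e^*\mapsto e^*,\qquad f^*\mapsto f^*+(e^*)^2$$
defines an automorphism of $L_2$. Its inverse is obtained by changing the two signs.

(ii). Cycles without exits must be excluded, as the automorphism $x\mapsto x^{-1}$ of $K[x,x^{-1}]$ shows.
\end{examples}

\begin{notation}\label{PQ}
Given an isomorphism as in Theorem \ref{rigidity}, we use it to identify the two algebras with a single algebra $L$. We write $A=KE$, $I=I_E$, $B=KF$, $J=I_F$, $m=\pi_F(\ell)$, and
$$P:=AJ^{m+1},\qquad Q:=\{z\in L\mid zP\subseteq B\}.$$
Then $P$ is an $A$-$B$-bimodule and $Q$ is a $B$-$A$-bimodule.
\end{notation}

\begin{lemma}\label{bimodules}
\begin{enumerate}[\rm (i)]
\item $J^{m+1}\subseteq P\subseteq J$ and $J^{m+\ell+1}\subseteq IP$. In particular, $Q$ contains $B$ and the ghost edges of $F$.
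\item There are $p_i\in P$ and $z_i\in Q$, at most $\pi_F(m+2)$ of each, such that $\sum p_iz_i=1$ and $Q=\sum Bz_i$.
\item There is $n\ge1$ such that $PQI^n\subseteq QI^n\subseteq A$.
\item $P$ is a finitely generated left $A$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). The first inclusions follow from Theorem \ref{rigidity}. By (\ref{absorb}), $e^*J^{m+\ell+1}\subseteq P$ for $e\in E^1$. Now use $1=\sum ee^*$.

(ii). The right ideal $P$ of $B$ is projective. It is generated by a basis $\{p_i\}$ of its elements of degree at most $m+1$. Let $\theta_i\colon P\to B$ be a dual basis and put $z_i=\sum_{\gamma\in F^{m+1}}\theta_i(\gamma)\gamma^*$. Left multiplication by $z_i$ agrees with $\theta_i$ on $J^{m+1}$. Hence $(z_ip-\theta_i(p))J^{m+1}=0$, and so $z_ip=\theta_i(p)$, for all $p\in P$. Thus $z_i\in Q$ and $\sum p_iz_i=1$. Every $z\in Q$ equals $\sum(zp_i)z_i$.

(iii). Theorem \ref{rigidity} for $\varphi^{-1}$ gives $BI^{m'}\subseteq A$ for some $m'$. By (\ref{absorb}) there is $n$ with $z_iI^n\subseteq I^{m'}$ for all $i$. Also $PQ\subseteq BQ=Q$.

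(iv). We have $QI^nPL=L$, so $QI^nP\supseteq J^j$ for some $j$, by Lemma \ref{local}. Write each $\gamma\in F^j$ as a sum of products $qp$ with $q\in QI^n$ and $p\in P$. Since $Pq\subseteq A$, the finitely many elements $p$ which occur generate a left $A$-submodule of $P$ containing $\sum_\gamma P\gamma=PJ^j$. This has finite codimension in $P$, by (i).
\end{proof}

To treat Morita equivalences we use a standard reduction. By \emph{adding sources} to a graph we mean adding finitely many vertices, each of which receives no edge and emits a single edge, to an old vertex. This preserves extremality and $\det(1-N_E)$.

\begin{lemma}\label{sources}
If $L_K(E)$ and $L_K(F)$ are Morita equivalent, then $L_K(E')\cong L_K(F')$ for some graphs $E'$, $F'$ obtained from $E$, $F$ by adding sources.
\end{lemma}
\begin{proof}
Write $L_K(F)\cong{\rm End}(G)$ for a progenerator $G$ over $L_K(E)$. Some power $G^k$ has $L_K(E)$ as a direct summand. By \cite[Theorem 3.5]{AMP} every finitely generated projective module is a direct sum of modules $vL_K(E)$, so $G^k\cong\bigoplus_v(vL_K(E))^{n_v}$ with all $n_v\ge1$.

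Form $E'$ by adding $n_v-1$ sources pointing to each vertex $v$. The corner of $L_K(E')$ at the old vertices is $L_K(E)$, and each new vertex is equivalent, as an idempotent, to the vertex it points to. Hence $L_K(E')\cong{\rm End}(G^k)\cong M_k(L_K(F))$. In the same way $M_k(L_K(F))\cong L_K(F')$.
\end{proof}

\begin{corollary}\label{morita}
Let $E$ and $F$ be extreme graphs. Then $L_K(E)$ and $L_K(F)$ are Morita equivalent if and only if there is a Morita context between $KE$ and $KF$ whose trace ideals $\mathfrak a$, $\mathfrak b$ satisfy
$$I_E^k\subseteq\mathfrak a\subseteq I_E\quad\hbox{and}\quad I_F^k\subseteq\mathfrak b\subseteq I_F\quad\hbox{for some }k.$$
\end{corollary}
\begin{proof}
Suppose the algebras are Morita equivalent, and use Notation \ref{PQ} for the graphs $E'$, $F'$ of Lemma \ref{sources}. Put $P'=PJ\subseteq J$ and $Q'=QI^{n+1}\subseteq I$. Then $P'Q'\subseteq I$ and $Q'P'\subseteq J$. Both products generate $L$ as a right ideal, so they contain powers of $I$ and $J$, respectively. Let $p$ and $q$ be the sums of the vertices of $E$ and $F$. Then $pA=pAp=KE$ and $I=Ip$, and likewise for $q$. So $pP'$ and $qQ'$ form the required context.

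Conversely, Lemma \ref{local} shows that $-\otimes_{KE}L_K(E)$ is exact, has a fully faithful right adjoint and kills exactly the torsion modules. So the category of $L_K(E)$-modules is the quotient of the category of $KE$-modules by the localizing subcategory generated by the modules which $\mathfrak a$ annihilates. The same holds for $F$ and $\mathfrak b$. By M\"uller's theorem \cite{Mu}, the two quotient categories defined in this way by the trace ideals of a Morita context are equivalent.
\end{proof}

\section{The inverse of an isomorphism}\label{inverse}

The exponent in Lemma \ref{bimodules} (iii) was obtained from $\varphi^{-1}$. Our aim in this section is to bound it using $\varphi$ alone. The following proposition bounds the number of ghost edges in a bimodule by its rank.

\begin{proposition}\label{rank}
Let $E$ be an extreme graph with $\rho$ vertices, $A=KE$, $I=I_E$ and $L=L_K(E)$. Let $T\subseteq L$ be an $A$-bimodule which is finitely generated on the left. Then $TI^k\subseteq A$ for $k=\pi_E(\rho)\dim_K(T/IT)$.
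\end{proposition}
\begin{proof}
A finitely generated left $A$-submodule of $L$ lies in some $L^{(n)}$, so it is projective. Put $T_j=T\cap L^{(j)}$. It is isomorphic to the kernel of the split epimorphism $T\oplus L^{(j)}\to T+L^{(j)}$, so it is finitely generated. As with any finitely generated projective module over a path algebra, we may write $T_j\cong\bigoplus_v(Av)^{t_{j,v}}$. For $d\in\mathbb Z^{E^0}$ put $t_j(d)=\sum_vt_{j,v}d_v$. If $N$ has dimension vector $d$, that is, $d_v=\dim Nv$, then $t_j(d)=\dim N\otimes_AT_j$.

A module $N$ is torsion-free exactly when the maps $Nv\to\bigoplus_{s(e)=v}Nr(e)$ are injective. So the dimension vectors of the finite-dimensional torsion-free modules form the set
$$\mathcal C=\{d\in\mathbb Z^{E^0}\mid 0\le d\le N_Ed\}.$$
Let $\lambda=\sum_{i<\rho}N_E^i\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. Every vertex is the source of at least two paths of length $\rho$, so $N_E\lambda-\lambda=N_E^\rho\mathbf 1-\mathbf 1\ge\mathbf 1$. Hence, for each $d\in\mathcal C$, we have $h\lambda-d\in\mathcal C$ for large $h$. Also $1\le\lambda_v\le\pi_E(\rho)$.

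We claim that $T_j\ne T_{j+1}$ implies $t_j(\lambda)<t_{j+1}(\lambda)$. The map $z\mapsto(z\gamma+A)_{\gamma\in E^j}$ embeds the left module $T_{j+1}/T_j$ in a direct sum of copies of $L/A$. Let $N$ be torsion-free, of dimension vector $d$. Then ${\rm Tor}_1^A(N,L/A)=0$ by Lemma \ref{local}. Since $A$ is hereditary, ${\rm Tor}_1^A(N,T_{j+1}/T_j)=0$ as well. Therefore
$$t_{j+1}(d)-t_j(d)=\dim N\otimes_A(T_{j+1}/T_j)\ge0 .$$
If this linear function of $d$ vanishes at $\lambda$, it vanishes on all of $\mathcal C$. In that case take $z\in T_{j+1}$ and $\gamma\in E^j$. For every finite-dimensional torsion-free $N$, the image of $N\otimes z\gamma$ in $N\otimes_A(L/A)$ is zero, that is, $Nz\gamma\subseteq N$. By Lemma \ref{reflexive}, $z\gamma\in A$. So $z\in T_j$, and the claim is proved.

If $T_j=T_{j+1}$ and $z\in T_{j+2}$, then $ze\in T_{j+1}=T_j$ for every edge $e$, so $z\in T_{j+1}$. Thus the chain $T_0\subseteq T_1\subseteq\cdots$ increases strictly until it reaches $T$. The integers $t_j(\lambda)\ge0$ increase strictly with it, and their last value is at most $\pi_E(\rho)\dim(T/IT)=k$. Hence $T=T_k$.
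\end{proof}

\begin{theorem}\label{bound}{\rm\bf (Bound for the inverse).}
Let $E$ and $F$ be extreme graphs, $\rho=|E^0|$, and let $\varphi\colon L_K(E)\to L_K(F)$ be an isomorphism of length at most $\ell$. Then $\varphi^{-1}$ has length at most
$$b(\ell):=2\rho\,\pi_E(\rho)\,\pi_F\big(\pi_F(\ell)+\ell+1\big)^2 .$$
\end{theorem}
\begin{proof}
Use Notation \ref{PQ} and Lemma \ref{bimodules}. The $A$-bimodule $T=AQ=\sum_iABz_i$ contains the vertices, edges and ghost edges of $F$. The left $A$-module $AB$ is generated by $P$ and the paths of $F$ of length at most $m$, so $T$ is finitely generated on the left.

Since $J^{m+\ell+1}\subseteq IP$, the space $AB/IAB$ is spanned by the products $v\gamma$, where $v\in E^0$ and $\gamma$ is a path of $F$ of length less than $m+\ell+1$. Hence $\dim(T/IT)\le\rho\,\pi_F(m+\ell+1)^2$. Put $k=b(\ell)/2$. Proposition \ref{rank} gives $zI^k\subseteq A$ for $z=\varphi^{-1}(g)$, whenever $g$ is a vertex, an edge or a ghost edge of $F$.

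The map $x\mapsto\varphi(x^*)^*$ is another isomorphism of length at most $\ell$, and its inverse sends $g^*$ to $z^*$. Therefore $z^*I^k\subseteq A$ too, so $z$ has no homogeneous component of degree greater than $k$. It follows that $z=\sum_{\gamma\in E^k}(z\gamma)\gamma^*$, where each $z\gamma\in A$ has degree at most $2k$.
\end{proof}

\begin{corollary}\label{decide}
Let $E$ and $F$ be extreme graphs.
\begin{enumerate}[\rm (i)]
\item A homomorphism $\varphi\colon L_K(E)\to L_K(F)$ of length at most $\ell$ is an isomorphism if and only if it kills no vertex and the finite-dimensional space $\varphi(L_K(E)_{\le b(\ell)})$ contains the vertices, edges and ghost edges of $F$.
\item If $K$ is a computable field, it is decidable whether a given homomorphism is an isomorphism.
\item If $L_K(E)$ is simple, the isomorphisms form a Zariski closed subset of the affine algebraic set of homomorphisms of length at most $\ell$.
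\end{enumerate}
\end{corollary}
\begin{proof}
A homomorphism which kills no vertex is injective, by the Cuntz--Krieger Uniqueness Theorem \cite{AAS}. So (i) follows from Theorem \ref{bound}. In the standard monomial bases \cite{AAS} the condition in (i) is a problem in linear algebra, which gives (ii).

In (iii) every homomorphism is injective. Let $y_1,\dots,y_h$ be a basis of $L_K(E)_{\le b(\ell)}$. The condition in (i) then says that $\varphi(y_1),\dots,\varphi(y_h),g$ are linearly dependent for each generator $g$. This is the vanishing of some minors which are polynomial in the coefficients of $\varphi$.
\end{proof}

For example, the endomorphisms of the Leavitt algebra $L_n$, $n\ge 2$, are the maps $e_i\mapsto ue_i$, $e_i^*\mapsto e_i^*u^{-1}$, where $u$ is a unit. The corollary determines which units give automorphisms.

\section{The sign of the determinant}\label{determinant}

In this section we place $KE$ and $KF$ as corners of one algebra $\Gamma$, and compute the determinant of an Euler form of $\Gamma$ from each of the two corners. The shape of $\Gamma$ is modelled on Auslander's algebra of a nilpotent ideal \cite{Au,KL}, and its analysis on that of strongly quasi-hereditary algebras \cite{Ri}.

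We keep Notation \ref{PQ} and fix $n$ as in Lemma \ref{bimodules} (iii).

\begin{definition}
Let $\Gamma\subseteq M_{n+1}(L)$ be the set of matrices, indexed by $0,\dots,n$, whose entries lie in
$$\Gamma_{00}=B,\qquad\Gamma_{i0}=P,\qquad\Gamma_{0j}=QI^j,\qquad\Gamma_{ij}=I^{j-i}+PQI^j\qquad(1\le i,j\le n).$$
Since $P$ and $Q$ are bimodules and $QP\subseteq B$, this is a subalgebra. Let $\ep_0,\dots,\ep_n$ be its diagonal idempotents.
\end{definition}

Note that $\Gamma_{nn}=A$, and that $I^j\subseteq PQI^j$ because $1\in PQ$. In what follows $(\ep,G)$ stands for either $(\ep_0,F)$ or $(\ep_n,E)$, so that $\ep\Gamma\ep=KG$.

\begin{lemma}\label{corners}
\begin{enumerate}[\rm (i)]
\item $\ep\Gamma$ is a finitely generated left $KG$-module.
\item As a right module, $\Gamma\ep\Gamma$ is a direct summand of a finite direct sum of copies of $\ep\Gamma$.
\item $\Gamma/\Gamma\ep\Gamma$ is finite-dimensional.
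\item For a $\Gamma$-module $M$, a power of $J$ annihilates $M\ep_0$ if and only if a power of $I$ annihilates $M\ep_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). We have $QI^j=\sum Bz_i\gamma$ and $PQI^j=\sum Pz_i\gamma$, where $\gamma$ runs over $E^j$. Apply Lemma \ref{bimodules} (iv).

(ii). Each entry $U$ of the column $\Gamma\ep$ is a right ideal of $KG$ containing a power of $I_G$, so it is finitely generated and projective. If $V$ is an entry of the row $\ep\Gamma$, then $U\otimes_{KG}V$ embeds in $U\otimes_{KG}L$, which embeds in $L$ by Lemma \ref{local}. Hence $\Gamma\ep\Gamma\cong\Gamma\ep\otimes_{KG}\ep\Gamma$, and the assertion follows.

(iv). For every $k\ge0$, both $\Gamma_{n0}J^k\Gamma_{0n}=PJ^kQI^n$ and $\Gamma_{0n}I^k\Gamma_{n0}=QI^{n+k}P$ generate $L$ as a right ideal. By Lemma \ref{local}, the first contains a power of $I$ and the second a power of $J$.

(iii). The nonzero entries of $\Gamma/\Gamma\ep_0\Gamma$ are quotients of the spaces $I^{j-i}/I^j$. The entries of $\Gamma/\Gamma\ep_n\Gamma$ are the spaces $\Gamma_{ij}/\Gamma_{in}\Gamma_{nj}$. For $i\ge1$ we have $\Gamma_{ij}\subseteq\Gamma_{nj}$ and $\Gamma_{in}\Gamma_{nj}\supseteq I^n\Gamma_{nj}$. For $i=0$ we have $\Gamma_{0n}\Gamma_{nj}\supseteq\Gamma_{0n}\Gamma_{n0}\Gamma_{0j}\supseteq J^k\Gamma_{0j}$ for some $k$. In both cases (i) gives finite dimension.
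\end{proof}

\begin{notation}
Let $\mathcal N$ be the category of finite-dimensional $\Gamma$-modules which satisfy the equivalent conditions of Lemma \ref{corners} (iv). It is closed under subquotients and extensions, and it contains every finite-dimensional module annihilated by $\ep_0$ or by $\ep_n$. The group $K_0(\mathcal N)$ is free on the simple modules in $\mathcal N$.

For $v\in G^0$ define $Z_v$ by the exact sequence
\begin{equation}\label{Zv}
0\to\bigoplus_{s(e)=v}r(e)\ep\Gamma\to v\ep\Gamma\to Z_v\to0,
\end{equation}
where the first map is $(y_e)\mapsto\sum ey_e$. It is injective, as one sees by multiplying by ghost edges in $L$.
\end{notation}

By Lemma \ref{corners} (i), $Z_v$ is finite-dimensional. Moreover $Z_v\ep=vKG/vI_G$ is one-dimensional, so $Z_v\in\mathcal N$. Recall that $M\mapsto M\ep$ is a bijection from the simple $\Gamma$-modules not annihilated by $\ep$ to the simple $KG$-modules. Hence $Z_v$ has exactly one composition factor not annihilated by $\ep$, and every simple module in $\mathcal N$ not annihilated by $\ep$ arises in this way from exactly one $v$.

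\begin{proposition}\label{euler}
Every module in $\mathcal N$ has a finite resolution by finitely generated projective modules, and every simple module in $\mathcal N$ has endomorphism ring $K$. The Euler form
$$\chi(M,M')=\sum_i(-1)^i\dim{\rm Ext}^i_\Gamma(M,M')$$
has determinant $1$ on the subgroup of $K_0(\mathcal N)$ generated by the modules annihilated by $\ep_0$.
\end{proposition}
\begin{proof}
For $i\ge2$, row $i-1$ of $\Gamma$ is contained entrywise in row $i$. For $v\in E^0$ define
$$\Delta_{1,v}=v\ep_1\Gamma/v\ep_1\Gamma\ep_0\Gamma,\qquad\Delta_{i,v}=v\ep_i\Gamma/v\ep_{i-1}\Gamma\quad(2\le i\le n).$$
By Lemma \ref{corners} (ii), each of these is a quotient of two finitely generated projective modules. We have $\Delta_{i,v}\ep_0=0$ and
$$\Delta_{i,v}\ep_j=v(I^{j-i}+PQI^j)\big/v(I^{j-i+1}+PQI^j)\qquad(j\ge1).$$
This is zero for $j<i$, and for $j=i$ it is spanned by the generator $v\ep_i$. The components with $j>i$ form a submodule, because $\Gamma_{ij}\Gamma_{ji}\subseteq I+PQI^i$ for such $j$. So a nonzero $\Delta_{i,v}$ has a one-dimensional quotient $\Sigma_{i,v}$, concentrated at $v\ep_i$, and its other composition factors are annihilated by $\ep_0,\dots,\ep_i$.

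Let $M$ be simple with $M\ep_0=0$. Take the least $i$ with $M\ep_i\neq0$, and $v$ with $Mv\ep_i\ne0$. Then $M$ is a quotient of $\Delta_{i,v}$, so $M\cong\Sigma_{i,v}$. By descending induction on $i$, all the $\Sigma_{i,v}$ have finite resolutions by finitely generated projective modules. The sequence (\ref{Zv}) for $\ep=\ep_0$ then gives the same for the remaining simple modules in $\mathcal N$, hence for all of $\mathcal N$. For a simple $M\in\mathcal N$, either $M$ or $M\ep_0$ is one-dimensional, so ${\rm End}(M)=K$.

Finally, the nonzero $\Delta_{i,v}$ are a basis of the subgroup in the statement. Their resolutions give $\chi(\Delta_{i,v},\Delta_{j,w})=\delta_{i,j}\delta_{v,w}$ for $i\le j$. So the matrix of $\chi$ in this basis is unitriangular.
\end{proof}

A finite-dimensional algebra is \emph{split} if all its simple modules have endomorphism ring $K$. We allow the zero algebra, whose Cartan determinant is $1$.

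\begin{theorem}\label{main}{\rm\bf (The determinant under Morita equivalence).}
Let $E$ and $F$ be extreme graphs such that $L_K(E)$ and $L_K(F)$ are Morita equivalent. Then there is a split finite-dimensional $K$-algebra $D$ of finite global dimension such that
$$\det(1-N_F)=\det C_D\cdot\det(1-N_E).$$
In particular, an isomorphism $L_2\cong L_{2-}$ over $K$ would give a counterexample to the Cartan determinant conjecture over $K$.
\end{theorem}
\begin{proof}
By Lemma \ref{sources} we may assume that the algebras are isomorphic, and form $\Gamma$. Let $(\ep,G)$ be either of the two corners. The modules $Z_v$, together with the simple modules annihilated by $\ep$, are a basis of $K_0(\mathcal N)$. By (\ref{Zv}),
$$\chi(Z_v,Z_w)=(1-N_G)_{v,w},\qquad\chi(Z_v,M)=0\ \hbox{ if }M\ep=0 .$$
The determinant of an integral bilinear form does not depend on the basis, so
$$\det\chi=\det(1-N_G)\cdot\det\chi_\ep,$$
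where $\chi_\ep$ is the restriction of $\chi$ to the modules annihilated by $\ep$. By Proposition \ref{euler}, $\det\chi_{\ep_0}=1$. Comparing the two corners, we get
$$\det(1-N_F)=\det\chi_{\ep_n}\cdot\det(1-N_E).$$

Put $D=\Gamma/\Gamma\ep_n\Gamma$. It is finite-dimensional by Lemma \ref{corners} (iii) and split by Proposition \ref{euler}. By Lemma \ref{corners} (ii), the ideal $\Gamma\ep_n\Gamma$ is projective and has no nonzero map to a $D$-module. So ${\rm Ext}^i_\Gamma(D,M')=0$ for all $i>0$ and all $D$-modules $M'$. Hence free resolutions over $D$ compute ${\rm Ext}_\Gamma$, that is,
$${\rm Ext}^i_D(M,M')\cong{\rm Ext}^i_\Gamma(M,M')$$
for all $D$-modules $M,M'$. By Proposition \ref{euler}, $D$ has finite global dimension, and $\chi_{\ep_n}$ is its Euler form.

The indecomposable projective $D$-modules and the simple ones are dual bases for this form. So its matrix in the basis of simple modules is the inverse of $C_D$, up to transposition. Both matrices are integral, hence $\det\chi_{\ep_n}=\det C_D$.
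\end{proof}

\begin{corollary}\label{classification}
Assume that the Cartan determinant conjecture holds for split finite-dimensional $K$-algebras. Let $E$ and $F$ be finite graphs whose Leavitt path algebras are purely infinite simple. Then:
\begin{enumerate}[\rm (i)]
\item $L_K(E)$ and $L_K(F)$ are Morita equivalent if and only if their $K_0$ groups are isomorphic and $\det(1-N_E)=\det(1-N_F)$.
\item $L_K(E)\cong L_K(F)$ if and only if $\det(1-N_E)=\det(1-N_F)$ and some isomorphism of the $K_0$ groups preserves the class of the unit.
\end{enumerate}
The same holds for Morita equivalence and isomorphism of rings. In particular, under this assumption, $L_2\not\cong L_{2-}$.
\end{corollary}
\begin{proof}
The conditions are sufficient by \cite[Theorem 1.25 and Corollary 2.7]{ALPS}, and necessary by Theorem \ref{main}.

For a Morita equivalence of rings, the proof of Lemma \ref{sources} gives a ring isomorphism $L_K(E')\to L_K(F')$. Both centers are $K$, by the structure theorem for the center \cite{CMMSS}, so this isomorphism induces an automorphism $\sigma$ of $K$. Composing with the ring automorphism of $L_K(F')$ which applies $\sigma^{-1}$ to the coefficients makes it $K$-linear.
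\end{proof}

\begin{thebibliography}{99}

\bibitem{AAS} G. Abrams, P. Ara, M. Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Math. 2191, Springer, 2017.

\bibitem{ALPS} G. Abrams, A. Louly, E. Pardo, C. Smith, Flow invariants in the classification of Leavitt path algebras, \emph{J. Algebra} \textbf{333} (2011), 202--231.

\bibitem{AB} P. Ara, M. Brustenga, Module theory over Leavitt path algebras and $K$-theory, \emph{J. Pure Appl. Algebra} \textbf{214} (2010), 1131--1151.

\bibitem{AMP} P. Ara, M. A. Moreno, E. Pardo, Nonstable $K$-theory for graph algebras, \emph{Algebr. Represent. Theory} \textbf{10} (2007), 157--178.

\bibitem{Au} M. Auslander, \emph{Representation dimension of Artin algebras}, Queen Mary College Mathematics Notes, London, 1971.

\bibitem{BCW} H. Bass, E. H. Connell, D. Wright, The Jacobian conjecture: reduction of degree and formal expansion of the inverse, \emph{Bull. Amer. Math. Soc.} \textbf{7} (1982), 287--330.

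\bibitem{BD} B. Bilich, A. Dor-On, Graded classification of Leavitt path algebras in terms of strong shift equivalence, arXiv:2609.11834.

\bibitem{BCMNO} C. Bleak, P. Cameron, Y. Maissel, A. Navas, F. Olukoya, The further chameleon groups of Richard Thompson and Graham Higman: automorphisms via dynamics for the Higman groups $G_{n,r}$, arXiv:1605.09302.

\bibitem{CG} L. Chen, Q. Guo, The Cartan determinant conjecture for representation-finite Artin algebras, arXiv:2610.14638.

\bibitem{CS} R. Conti, W. Szyma\'nski, Labeled trees and localized automorphisms of the Cuntz algebras, \emph{Trans. Amer. Math. Soc.} \textbf{363} (2011), 5847--5870.

\bibitem{CMMSS} M. G. Corrales Garc\'{\i}a, D. Mart\'{\i}n Barquero, C. Mart\'{\i}n Gonz\'alez, M. Siles Molina, J. F. Solanilla Hern\'andez, Extreme cycles. The center of a Leavitt path algebra, \emph{Publ. Mat.} \textbf{60} (2016), 235--263.

\bibitem{CH} G. Corti\~nas, R. Hazrat, Classification conjectures for Leavitt path algebras, arXiv:2401.04262.

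\bibitem{En} H. Enomoto, The Cartan determinant conjecture for representation-finite algebras, arXiv:2608.23132.

\bibitem{JS} R. Johansen, A. P. W. S{\o}rensen, The Cuntz splice does not preserve $*$-isomorphism of Leavitt path algebras over $\mathbb Z$, arXiv:1507.01247.

\bibitem{KN} S. Kuroda, T. G. Nam, Anick type automorphisms and new irreducible representations of Leavitt path algebras, \emph{J. Noncommut. Geom.} \textbf{17} (2023).

\bibitem{KL} A. Kuznetsov, V. A. Lunts, Categorical resolutions of irrational singularities, \emph{Int. Math. Res. Not.} (2015), no. 13, 4536--4625.

\bibitem{Le} J. Lewin, Free modules over free algebras and free group algebras: the Schreier technique, \emph{Trans. Amer. Math. Soc.} \textbf{145} (1969), 455--465.

\bibitem{LSZ} Y. Liu, Y. Shen, Z. Zhang, Cartan determinants in algebraic geometry, arXiv:2609.29598.

\bibitem{MM} K. Matsumoto, H. Matui, Continuous orbit equivalence of topological Markov shifts and Cuntz--Krieger algebras, \emph{Kyoto J. Math.} \textbf{54} (2014), 863--877.

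\bibitem{Mu} B. J. M\"uller, The quotient category of a Morita context, \emph{J. Algebra} \textbf{28} (1974), 389--407.

\bibitem{Ri} C. M. Ringel, Iyama's finiteness theorem via strongly quasi-hereditary algebras, \emph{J. Pure Appl. Algebra} \textbf{214} (2010), 1687--1692.

\bibitem{W} G. V. Wilson, The Cartan map on categories of graded modules, \emph{J. Algebra} \textbf{85} (1983), 390--398.

\bibitem{Z} D. Zacharia, On the Cartan matrix of an Artin algebra of global dimension two, \emph{J. Algebra} \textbf{82} (1983), 353--357.

\end{thebibliography}
\end{document}
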